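\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\setlist{nosep}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\title{Integer programs with nearly totally unimodular matrices:\\ the $\Delta$-modular case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm for integer programs whose coefficient matrix has full column rank, has \emph{maximal} minors bounded by a constant, and is totally unimodular up to a constant number of rows and columns. Aprile et al.\ obtained such an algorithm under two further assumptions: that minors of every size are bounded, and that the totally unimodular part is a transposed network matrix. We remove both.

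The first step is polyhedral. We show that the integer hull is a linear section of the integer hull of a totally unimodular system with a constraint in a finite group. We then optimize over the latter along Seymour's decomposition. Cographic pieces are handled by a theorem on submodular functions, and graphic pieces by a theorem on cycles in group-labelled digraphs. No graph minor theory is used.
\end{abstract}

\section{Introduction}

Consider the integer program
\begin{equation}\label{IP}
\max\{p^\intercal x : Mx\le b,\ x\in\Z^n\}\tag{IP}
\end{equation}
with integer data. The matrix $M$ is \emph{$\Delta$-modular} if it has rank $n$ and its $n\times n$ minors are at most $\Delta$ in absolute value. It is \emph{totally $\Delta$-modular} if this bound holds for minors of every size. It is conjectured that \eqref{IP} is solvable in polynomial time for $\Delta$-modular matrices when $\Delta$ is fixed, see~\cite{She,NNSZ}. Artmann, Weismantel \& Zenklusen~\cite{AWZ} proved this for $\Delta=2$. For $\Delta\ge3$ even the totally $\Delta$-modular case is open~\cite{FGH}.

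Progress has followed two lines. The first concerns totally unimodular (TU) systems with congruences. N\"agele, Santiago \& Zenklusen~\cite{NSZ} and N\"agele, N\"obel, Santiago \& Zenklusen~\cite{NNSZ} gave randomized feasibility tests for a constraint in a group of order at most~$4$. For optimization, these papers treat network matrices with a randomized algorithm and unary costs. Transposed network matrices with a prime power modulus are covered by work of N\"agele, Sudakov \& Zenklusen~\cite{NSuZ}.

The second line assumes total $\Delta$-modularity and relies on graph minors. Fiorini, Joret, Weltge \& Yuditsky~\cite{FJWY} settled matrices with two nonzeros per row or per column, and Kober~\cite{Kob} allowed constantly many extra rows and columns in the former case. Aprile, Fiorini, Joret, Kober, Seweryn, Weltge \& Yuditsky~\cite{AFJ} introduced \emph{nearly TU} matrices, which become TU when constantly many rows and columns are deleted. They solved \eqref{IP} in strongly polynomial time when $M$ is totally $\Delta$-modular and the remaining TU matrix is the transpose of a network matrix.

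\subsection{Main contribution}

We prove the conjecture, in its stronger form, for all nearly TU matrices.

\begin{theorem}\label{thm:main}
Fix $k,\Delta\ge1$. There is a deterministic polynomial-time algorithm for \eqref{IP} when $M$ is $\Delta$-modular and becomes TU after deleting at most $k$ rows and $k$ columns. Its number of arithmetic operations is polynomial in the encoding length of $M$ alone.
\end{theorem}

If $M$ is totally $\Delta$-modular and nearly TU, then writing $x=x^+-x^-$ with $x^\pm\ge0$ gives a matrix to which Theorem~\ref{thm:main} applies, and the algorithm is strongly polynomial. This contains the main theorem of~\cite{AFJ}, as well as the graphic case and the case of general TU matrices, which were left open there.

Bounding only the maximal minors admits many more problems. For example, if $A$ is TU of full column rank, then the system $Ax\le b$, $w^\intercal x+qz=r$ is $q$-modular for \emph{every} integer vector $w$. Its smaller minors can be arbitrarily large, and the graph underlying $A$ need not exclude any rooted minor. Theorem~\ref{thm:main} allows such congruences together with the side constraints of~\cite{AFJ}, so it joins the two lines of work above. It does not settle the conjecture for general matrices; see Section~\ref{sec:discussion}.

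\subsection{Approach}

The deleted rows and columns give rise to congruences, and to equations whose left-hand sides are bounded on the circuits of the TU part. Instead of analyzing the structure that these equations force, we relax each of them to a congruence. For suitable constant moduli nothing is lost: reimposing the equations on the convex hull of the relaxed problem creates no fractional vertex. This is akin to the periodicity results of Eisenbrand \& Rothvoss~\cite{ER} and Ligthart~\cite{Lig}. Our moduli are divisible by many primes, so the known algorithms for congruences do not apply.

We solve the relaxed problem by dynamic programming over Seymour's decomposition~\cite{Sey80}. At a cographic piece, we show that fixing boundedly many values turns the constrained optimum into an unconstrained one. This is the strategy of~\cite{NSuZ}, with an argument that works for every finite abelian group. At a graphic piece, we cut the graph along metric balls, as in region growing for digraphs~\cite{Sey95}, into parts whose labels lie in proper subgroups.

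\section{Overview}\label{sec:overview}

Throughout, $G$ is a fixed finite abelian group of order $m$, and \emph{bounded} means bounded in terms of the fixed parameters. For $\gamma\in G^E$ and $x\in\Z^E$, the \emph{label} of $x$ is $\gamma(x)=\sum_e x_e\gamma_e$. We use two simple facts about $G$.
\begin{itemize}
\item[(G1)] Every sequence of $m$ elements has a nonempty subsequence with sum zero.
\item[(G2)] If $\varnothing\ne\Sigma\subsetneq G$, then $H=\{g:\Sigma+g=\Sigma\}$ is a proper subgroup, and $\Sigma\cup(\Sigma+g)\supsetneq\Sigma$ for $g\notin H$.
\end{itemize}
A \emph{circuit} of a matrix is a primitive integer vector of minimal support in its kernel. A matrix, viewed as a configuration of column vectors, is \emph{regular} if all its circuits have entries in $\{0,\pm1\}$. Equivalently, it has the same kernel as a TU matrix. In that case every integer kernel vector is a \emph{conformal} sum of circuits, meaning that all summands lie in one orthant.

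\subsection{From equations to congruences}

\begin{problem}\label{prob}
Fix $k$, $\Delta$ and $G$. Given a TU matrix $A$ with column set $E$, a matrix $W\in\Z^{k\times E}$ with $\|Wz\|_\infty\le\Delta$ for all circuits $z$ of $A$, integer vectors $b,c,d,\ell,u$, labels $\gamma\in G^E$ and $g\in G$, solve
\[
\min\{c^\intercal x: Ax=b,\ Wx=d,\ \gamma(x)=g,\ \ell\le x\le u,\ x\in\Z^E\}.
\]
\end{problem}

\begin{lemma}\label{lem:reduction}
The integer programs of Theorem~\ref{thm:main} reduce to polynomially many instances of Problem~\ref{prob} with bounded parameters. The size of these instances, and the number of arithmetic operations used, are polynomial in the encoding length of $M$.
\end{lemma}

\begin{proposition}\label{prop:section}
There are integers $q_1,\dots,q_k\ge1$, depending only on $k$, $\Delta$ and $G$, with the following property. Let $X$ be the feasible set of an instance of Problem~\ref{prob}, and let $X_0$ be obtained by replacing each equation $W_ix=d_i$ with $W_ix\equiv d_i\pmod{q_i}$. Then $\conv X=\conv X_0\cap\{x:Wx=d\}$.
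\end{proposition}

\begin{theorem}\label{thm:group}
For $k=0$ and every fixed $G$, Problem~\ref{prob} can be solved in polynomial time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:reduction}. Theorem~\ref{thm:group}, for the group $G\times\prod_i\Z/q_i\Z$, optimizes linear functions over $\conv X_0$. By the equivalence of optimization and separation~\cite[Chapter~6]{GLS}, we can find an optimal vertex of $\conv X_0\cap\{x:Wx=d\}$ in polynomial time, or decide that this polytope is empty. By Proposition~\ref{prop:section}, such a vertex lies in $X$.
\end{proof}

\subsection{The two combinatorial ingredients}

The cographic pieces in Theorem~\ref{thm:group} are handled by the following result. For cyclic groups of prime power order it follows from the method of~\cite{NSuZ}.

\begin{theorem}\label{thm:pins}
Let $f:2^N\to\R$ be submodular and $\gamma\in G^N$. Suppose that $\gamma(T)\ne\gamma(N)$ whenever $f(T)<f(N)$. Then there is a set $I\subseteq N$, of size bounded in terms of $m$, such that $f(T)\ge f(N)$ for all $T\supseteq I$.
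\end{theorem}

For the graphic pieces, consider a digraph whose arcs have labels in $G$ and nonnegative costs. Loops and parallel arcs are allowed, and paths and cycles are directed. A \emph{flower} is a strongly connected subgraph in which the labels of the cycles generate $G$. In a flower, any two vertices are joined by walks of every label. A \emph{packing} gives nonnegative weights to flowers so that those containing any given vertex have total weight at most~$1$.

\begin{theorem}\label{thm:flowers}
There are $K,C\ge1$, depending only on $m$, such that the following holds. If the flowers of cost at most $1$ have a packing of total weight $K$, then for every $g\in G$ there are vertex-disjoint cycles of total label $g$ and total cost at most $C$.
\end{theorem}

This is related in spirit to the half-integral Erd\H{o}s--P\'osa theorem for directed odd cycles~\cite{KKKX}. Our proof is algebraic and uses no grid theorem.

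\subsection{Outline}

Section~\ref{sec:reduction} proves Lemma~\ref{lem:reduction} and Proposition~\ref{prop:section}. Section~\ref{sec:sums} sets up the dynamic program for Theorem~\ref{thm:group}. Section~\ref{sec:cographic} treats cographic pieces and proves Theorem~\ref{thm:pins}, and Section~\ref{sec:graphic} treats graphic pieces. Theorem~\ref{thm:flowers} is proved in Section~\ref{sec:flowers}.

\section{Subdeterminants, circuits and congruences}\label{sec:reduction}

\subsection{Proof of Lemma~\ref{lem:reduction}}

Solve the LP relaxation by Tardos' algorithm~\cite{Tar}. We may assume it has an optimal solution $\bar x$, since in the unbounded case it suffices to test feasibility. If \eqref{IP} is feasible, the proximity argument of Cook, Gerards, Schrijver \& Tardos~\cite{CGST} gives an optimal solution $x$ with
\begin{equation}\label{eq:prox}
\|M(x-\bar x)\|_\infty\le n\Delta .
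\end{equation}
(It writes $x-\bar x$ as a combination, with coefficients in $[0,1]$, of at most $n$ integer vectors $r$ for which the entries of $Mr$ are maximal minors of $M$ up to sign.) Translate by $\lfloor\bar x\rfloor$, restrict to \eqref{eq:prox}, and round the objective by the method of Frank \& Tardos~\cite{FT}. All numbers then have size polynomial in that of $M$.

The rows and columns to be deleted can be found by enumeration, as TU matrices can be recognized in polynomial time~\cite{Tru}. After deleting at most $k$ further columns, the TU part $A$ has full column rank. Let $U$ consist of the deleted columns restricted to the rows of $A$. If $z$ is integer and $Uz$ lies in the column space of $A$, then $Uz=Ax$ for an integer $x$. So unimodular column operations bring $M$ to the form
\[
\begin{bmatrix}A&U_1&0\\ W'&V_1&V_2\end{bmatrix},
\]
where $[A\ U_1]$ and $V_2$ have full column rank. Call the variables $(x,z_1,z_2)$, and let $n_i$ be the dimension of $z_i$. Then $n_1\le2k$.

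For a row basis $B$ of $A$, put $U^B=U_1-AA_B^{-1}(U_1)_B$. This integer matrix has full column rank and vanishes on $B$. Choose $n_1$ rows $J$ with $\det U^B_J\ne0$. Each entry of $U^B_Jz_1$ is a $\pm1$-combination of at most $n+1$ entries of $Ax+U_1z_1$. By \eqref{eq:prox} there are thus polynomially many possibilities for $z_1$, and also for the values of the deleted rows. We enumerate them. What remains is a box constraint on $Ax$, and a condition
\begin{equation}\label{eq:lattice}
W'x-d'\in V_2\Z^{n_2}.
\end{equation}

For each set $I$ of $n_2+1$ deleted rows, define the linear form $w_I(v)=\det[v_I\ (V_2)_I]$. These forms vanish simultaneously exactly on the real column space of $V_2$. Let $q$ be a nonzero maximal minor of $V_2$. Then $q\det U^B_J$ is a maximal minor of $M$ up to sign, so $|q|\le\Delta$. By Cramer's rule, $q$ times any integer vector in the column space of $V_2$ lies in $V_2\Z^{n_2}$. Hence \eqref{eq:lattice} is equivalent to the equations $w_I(W'x)=w_I(d')$ together with a constraint in the quotient by $V_2\Z^{n_2}$ and all multiples of $q$. This is a group of order at most $\Delta^k$.

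Take $Ax$ as the new vector of variables. It ranges over the integer kernel of a TU matrix, and $x$ is an integer linear function of it. Every circuit has the form $\pm Ax$ with $x=A_B^{-1}\one_i$, for a row basis $B$ and some $i\in B$. It remains to bound $w_I(W'x)$ for such $x$.

Use unimodular column operations to turn the rows $B$ of $M$ into unit vectors. Then remove the rows $B\setminus\{i\}$ and their columns. The maximal minors of the resulting matrix are maximal minors of $M$ up to sign, and its rows $i$, $J$ and $I$ are
\[
\begin{bmatrix}1&0&0\\ a&U^B_J&0\\ (W'x)_I&*&(V_2)_I\end{bmatrix},\qquad a\in\{0,\pm1\}^J .
\]
After clearing $a$ with row $i$, the rows $J\cup I$ have determinant $\pm\det(U^B_J)\,w_I(W'x)$. By multilinearity this is a signed sum of at most $n_1+1$ maximal minors. Therefore $|w_I(W'x)|\le(2k+1)\Delta$. \qed

\subsection{Proof of Proposition~\ref{prop:section}}

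Call a nonzero vector of a lattice \emph{minimal} if it is not a conformal sum of two nonzero lattice vectors. We choose $q_k,q_{k-1},\dots,q_1$ in this order. Given $q_i$ for $i>j$, let
\[
L'_j=\{z\in\Z^E: Az=0,\ \gamma(z)=0,\ W_iz=0\text{ for }i<j,\ q_i\mid W_iz\text{ for }i>j\}.
\]
Write a minimal vector $z$ of $L'_j$ as a conformal sum of circuits. Count the circuits $z'$ of each type $(Wz',\gamma(z'))$; there are boundedly many types. The vector of counts is a minimal nonzero nonnegative solution of a fixed system of equations and congruences. By Dickson's lemma there are finitely many of these. So $|W_jz|\le\beta$ for a constant integer $\beta\ge1$. Put $q_j=\beta\cdot\beta!$ and $L_j=\{z\in L'_j: q_j\mid W_jz\}$.

We claim that $|W_jz|\le q_j$ for every minimal $z\in L_j$. Otherwise, say $W_jz\ge2q_j$. Write $z$ as a conformal sum of minimal vectors of $L'_j$. For each $a\in\{1,\dots,\beta\}$, group the summands of $W_j$-value $a$ into batches of total value $\beta!$. The positive summands left over have total value less than $q_j$, so there are at least $\beta$ batches. The sum of $\beta$ batches is a proper conformal part of $z$ in $L_j$, a contradiction.

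Let $X_j=\{x\in X_0:W_ix=d_i\text{ for }i\le j\}$. It suffices to show that each vertex $v$ of $\conv X_{j-1}\cap\{x:W_jx=d_j\}$ lies in $X_j$. This is clear if $v$ is a vertex of $\conv X_{j-1}$. Otherwise $v$ lies on an edge $[x,x']$ with $W_jx<d_j<W_jx'$. Write $x'-x$ as a conformal sum of minimal vectors $z_1,\dots,z_t\in L_j$. The points $x+z_i$ and $x'-z_i$ belong to $X_{j-1}$ and have sum $x+x'$, so they lie on the edge. Thus all the points $x+z_1+\dots+z_i$ lie on the edge and in $X_{j-1}$. At these points $W_j-d_j$ takes values in $q_j\Z$, and it changes by at most $q_j$ at each step. So one of them is $v$. \qed

\section{Dealing with $1$-sums, $2$-sums and $3$-sums}\label{sec:sums}

We prove Theorem~\ref{thm:group} by induction on $m$. The case $m=1$ is linear programming, so let $m\ge2$. The induction hypothesis enters through the next lemma.

\begin{lemma}\label{lem:narrow}
If the labels of all integer points of $\{x:Ax=b,\ \ell\le x\le u\}$ lie in one coset of a proper subgroup, then the instance can be solved in polynomial time.
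\end{lemma}

\begin{proof}
Eliminate the variables that are constant on the polytope, and let $z$ be an integer point in it. The cone of feasible directions at $z$ spans $\ker A$. Its integer points are sums of circuits $z'$ with $z+z'$ in the polytope. Hence these circuits generate the integer kernel, whose labels therefore form a proper subgroup $H$. Choose a basis. Give its elements the label $0$, and every other column the label of its fundamental circuit. The new labels lie in $H$, and the label of each integer point changes by the same amount.
\end{proof}

Let $z$ be an optimal vertex of the LP without the group constraint. Every circuit feasible at $z$ has nonnegative cost. By (G1), some optimal solution, if one exists, differs from $z$ by fewer than $m$ circuits. After translating, we may assume that $b=0$ and that all bounds lie in $[-m,m]$. After a lexicographic perturbation, \emph{distinct integer vectors in $[-m,m]^E$ have distinct costs}.

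\subsection{The decomposition}

A \emph{port} is the empty set, a single nonzero vector, or a \emph{triangle} $\{t_1,t_2,t_3\}$ of rank $2$ with $t_1+t_2+t_3=0$. In this subsection, vectors are taken up to sign. A \emph{split} of a configuration is a pair of proper subspaces $U',U''$ of its span that cover it and have $\dim(U'\cap U'')\le2$. This dimension is the \emph{order} of the split. We use the following standard facts~\cite{Sey80,Tru,Oxl}.
\begin{itemize}
\item[(S1)] For a split of least order of a regular configuration, $U'\cap U''$ is spanned by a port whose addition preserves regularity. Both can be found in polynomial time.
\item[(S2)] If the spans of two regular configurations meet in the span of a port contained in both, then their union is regular.
\item[(S3)] A simple regular configuration without a split is graphic, cographic or $R_{10}$. A corresponding graph can be found in polynomial time.
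\end{itemize}

\begin{lemma}\label{lem:tree}
In polynomial time we can find a rooted tree and a set of vectors $B_s$ for each node $s$, its \emph{bag}, such that:
\begin{enumerate}
\item the union of the bags is regular and contains the nonzero columns of $A$;
\item for each tree edge, the spans of the bags on its two sides meet in the span of a port that lies in the bags of both ends;
\item every bag is graphic, cographic or $R_{10}$;
\item if a bag is cographic and not graphic, then the triangles of its incident tree edges are the stars of distinct vertices of degree $3$ in its graph.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with one bag. While some bag has a split, take one of least order, add the port from (S1), and replace the bag by its intersections with $U'$ and $U''$. Each earlier port in the bag lies in $U'$ or in $U''$, since for a triangle two of its vectors do. Reattach the tree edges accordingly. The sum of the cubes of the ranks drops at each step. At the end (i)--(iii) hold by (S2) and (S3).

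A triangle in a cographic bag is a bond with three edges. Suppose both sides of the bond contain an edge. Together with the bond, each side then has at least four elements and hence rank at least $3$. The two ranks add up to the rank of the bag plus $2$, so we get a split. Thus every triangle is a star. Finally, if several tree edges at a bag of rank at least $3$ have the same triangle, attach them instead to a new neighboring node whose bag is that triangle.
\end{proof}

\subsection{Tables and steps}

Assign each column to a node whose bag contains it, and zero columns to the root. Let $E_s$ be the set of columns assigned to the subtree of $s$. Let $P_s$ be the port of the edge from $s$ to its parent, or $\varnothing$ for the root.

A \emph{solution} on a set of columns is an integer vector $x$ on these columns that obeys the bounds. Its \emph{boundary} is $Ax$. The \emph{table} of $s$ lists, for each $y$ in the span of $P_s$ and each $g\in G$, the cheapest solution on $E_s$ with boundary $y$ and label $g$, if there is one. In a basis extending a basis of $P_s$, all columns have coordinates in $\{0,\pm1\}$. So the tables have polynomial size. We compute them from the leaves up, and the table of the root contains the answer.

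Fix a node $s$ and a pair $(y,g)$, and let $x^*$ be the entry to be computed. A \emph{module} is either the set $E_r$ of a child $r$, with port $P_r$, or one column assigned to $s$, which is its own port (empty for a zero column). By Lemma~\ref{lem:tree}(ii), the boundary of $x^*$ on a module lies in the span of its port. The restriction of $x^*$ to the module is thus a known table entry.

A solution on a module is \emph{default} if it is the cheapest one with its boundary, regardless of label. There are fewer than $m$ modules on which $x^*$ is not default. Otherwise, by (G1), we could reset some of them to default without changing the total label. We \emph{guess} these modules and their entries, and regard them as fixed. Here and below, guessing means trying polynomially many possibilities and keeping the best valid result. All modules with an empty port are now determined as well.

We need two lemmas on modules.

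\begin{lemma}\label{lem:pieces}
Let $v$ be an integer vector on a module with $Av$ in the span of the port. If the port is a triangle, write $Av=\alpha t_i-\alpha't_j$ with $i\ne j$ and integers $\alpha,\alpha'\ge0$. Then $v$ is a conformal sum of $\{0,\pm1\}$-vectors, of which $\alpha$ have boundary $t_i$, $\alpha'$ have boundary $-t_j$, and the others have boundary $0$. The same holds for a port $\{t\}$, with $\alpha'=0$ and $t_i=\pm t$.
\end{lemma}

\begin{proof}
Append the columns $t_i,t_j$ and decompose the kernel vector $(v,-\alpha,\alpha')$ conformally into circuits. Suppose one of them uses both new columns. Its part in the module has boundary $t_i-t_j=2t_i+t_l$, where $t_l$ is the third vector of the triangle. Exchanging $t_j$ for $t_l$ gives a circuit with an entry $\pm2$, contradicting regularity.
\end{proof}

Let $z$ be a solution that is default on all modules under consideration. A \emph{step} at $z$ is a vector $v$ on one module, with port $P$, such that $z+v$ is a solution and $Av\in\{0\}\cup\pm P$. It is a \emph{loop} if $Av=0$. Loops have nonnegative cost. The cheapest step with a given boundary and label can be read off the tables. As in~\cite{AWZ}, we would like to treat steps as parallel copies of port vectors. The next lemma makes this possible although several steps in one module may together violate the bounds.

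\begin{lemma}\label{lem:marks}
We can mark at most $m^2$ modules so that the following holds. Let $v_1,\dots,v_t$ be steps at $z$ in unmarked modules. Suppose that in each module their boundaries add up to $0$ or to a port vector up to sign. Then some solution has the same label as $z+\sum_iv_i$, the same boundary on every module, and no larger cost.
\end{lemma}

\begin{proof}
For each label, mark the $m$ modules with the cheapest loops of that label, or all modules with such a loop if there are fewer. In each module, apply Lemma~\ref{lem:pieces} to the sum of the given steps. Each piece is a step, since it changes a coordinate by one only in a direction in which some $v_i$ changes it. At most one piece per module is not a loop.

Discard nonempty sets of loops of total label zero until fewer than $m$ loops remain altogether. Replace each remaining loop by a loop of the same label and no larger cost in a marked module, using distinct modules. Now there is at most one step per module, so adding them all to $z$ gives a solution.
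\end{proof}

If $B_s$ is $R_{10}$, it contains no triangle. Guess the total boundary and label of the modules on each of its ten vectors. This leaves ten independent problems whose bags have rank one and are therefore graphic. It remains to treat cographic and graphic bags.

\section{Algorithm for the cographic case}\label{sec:cographic}

\subsection{Fixing boundedly many potentials}

Suppose $B_s$ is cographic and not graphic. Regard $P_s$ as the port of one more fixed module, with boundary $-y$. In the graph of $B_s$, replace each edge by a path having one edge for each module whose port contains it. By Lemma~\ref{lem:tree}(iv), we can arrange that each module with a triangle port owns the three edges at one vertex, its \emph{center}. The \emph{terminals} of a module are the neighbors of its center, or the ends of its only edge.

The integer kernel of a cographic configuration consists of the differences of integer vertex potentials. So the families of module boundaries with sum zero are exactly those given by potentials $\pi\in\Z^V$, where $V$ is the set of terminals. A module with terminals $a_1,a_2,a_3$ gets the boundary $\sum_i\pi(a_i)t_i$. A module with terminals $a_1,a_2$ gets $(\pi(a_1)-\pi(a_2))t$. Let $\pi^*$ be a potential for $x^*$. Let $F(\pi)\in\R\cup\{\infty\}$ be the total cost of the default solutions with these boundaries on the modules that are not fixed.

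The function $F$ is submodular on $\Z^V$. Indeed, consider a triangle module and potentials $\pi,\pi'$, where $\pi'-\pi$ takes the values $d_1\ge d_2\ge d_3$ on the terminals. The difference of the two default solutions has boundary $(d_1-d_2)t_1-(d_2-d_3)t_3$. By Lemma~\ref{lem:pieces} it has a conformal part with boundary $(d_1^+-d_2^+)t_1-(d_2^+-d_3^+)t_3$. Transferring this part from one solution to the other gives solutions for $\pi\vee\pi'$ and $\pi\wedge\pi'$ of the same total cost. Modules with two terminals are similar.

As $F$ is also invariant under adding constants, it is L-convex. We use two consequences~\cite[Chapters~7 and~10]{Mur}. With the values on a nonempty set $I\subseteq V$ prescribed, $F$ can be minimized in polynomial time. Moreover, a point $\pi$ with $F(\pi)<\infty$ is a minimizer if $F(\pi\pm\one_S)\ge F(\pi)$ for all $S\subseteq V\setminus I$.

\begin{lemma}\label{lem:cographic}
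There is a nonempty set $I\subseteq V$ of bounded size, containing the terminals of the fixed modules, such that $\pi^*$ minimizes $F$ among the potentials that agree with $\pi^*$ on $I$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:marks} at $x^*$ to the modules that are not fixed. Put the terminals of all fixed and marked modules into $I$, as well as one arbitrary terminal. We enlarge $I$ so that no move $\pi^*+\one_S$ with $S\cap I=\varnothing$ improves $F$. The moves $\pi^*-\one_S$ are treated in the same way.

In each remaining module, subdivide each edge, with vector $t$ say, into two edges $e^+$ and $e^-$. Let $N$ consist of all vertices of the new graph that belong to no fixed or marked module. For $S\subseteq N$, the potential $\one_S$ induces a difference in $\{0,\pm1\}$ on each edge. A difference $+1$ on $e^+$ selects the cheapest step with boundary $t$ in that module. A difference $-1$ on $e^-$ selects the cheapest step with boundary $-t$. Let $h(S)$ be the total cost of the selected steps, plus a very large penalty for each other nonzero difference and for each selected step that does not exist.

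The function $h$ is a sum of submodular functions of two variables, and $h(\varnothing)=0$. On sets without a penalty, the total label of the selected steps is a linear function of the differences. So it equals $\gamma'(S)$ for some $\gamma'\in G^N$. In each module, the selected boundaries add up to $0$ or to a port vector up to sign. Hence, by Lemma~\ref{lem:marks} and the optimality of $x^*$, no set has $h(S)<0$ and $\gamma'(S)=0$.

Theorem~\ref{thm:pins}, applied to $T\mapsto h(N\setminus T)$, gives boundedly many vertices that meet every $S$ with $h(S)<0$. Add to $I$ the terminals among them. For each of the others, add the terminals of its module.

Now let $S_0\subseteq V\setminus I$ with $F(\pi^*+\one_{S_0})<\infty$. Extend $S_0$ to a set $S\subseteq N$ as follows. Put each center on the same side as the majority of its terminals. Put each subdivision vertex with the ends of its edge if they agree, and otherwise on the side that selects a step. Then $h(S)=F(\pi^*+\one_{S_0})-F(\pi^*)$. Also, $S$ avoids the vertices found above. So $h(S)\ge0$.
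\end{proof}

We guess $I$ and the values of $\pi^*$ on $I$, which up to a common constant lie in a polynomial range. Minimizing $F$ then yields $x^*$, since costs are distinct.

\subsection{A lemma on submodular functions}

\begin{lemma}\label{lem:element}
Let $\varphi:2^R\to\R_{\ge0}$ be submodular, let $\gamma\in G^R$, and let $H$ be a subgroup with $\gamma(R)\notin H$. Then there is $w\in R$ such that every $T\ni w$ has a subset $X$ with $\gamma(X)\notin H$ and $\varphi(X)\le2\varphi(T)$.
\end{lemma}

\begin{proof}
Call $T$ \emph{null} if it has no such subset. Suppose every $w$ lies in a null set, and choose one, $T_w$, with $\varphi(T_w)$ minimum.

Let $T=T_w$ and $T'=T_{w'}$. Let $V$ minimize $\varphi$ among the subsets of $T\cup T'$ that contain $T$ or $T'$. We claim that $\varphi(V)=\min\{\varphi(T),\varphi(T')\}$. Suppose $\varphi(V)$ is smaller, and let $X\subseteq V$ satisfy $\varphi(X)\le2\varphi(V)$. Then
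\begin{align*}
\varphi(X\cap T)&\le\varphi(X)+\varphi(T)-\varphi(X\cup T)\le\varphi(V)+\varphi(T)\le2\varphi(T),\\
\varphi(X\cap T\cap T')&\le\varphi(X\cap T)+\varphi(T')-\varphi(V)\le\varphi(T)+\varphi(T'),
\end{align*}
and likewise $\varphi(X\cap T')\le2\varphi(T')$. Since $T$ and $T'$ are null, the three sets $X\cap T$, $X\cap T'$ and $X\cap T\cap T'$ have labels in $H$. Hence so does $X$. Thus $V$ is null, which contradicts the choice of $T_w$ or $T_{w'}$.

Now take any of the chosen sets $T_1,\dots,T_j$, with $\varphi(T_1)$ largest. For $X\subseteq T_1$ the claim gives $\varphi(X\cup T_i)\ge\varphi(T_i)$, and so $\varphi(X\cap T_i)\le\varphi(X)$. It follows that $\varphi(T_1\cap\dots\cap T_j)\le\varphi(T_1)$, so this intersection has its label in $H$. The chosen sets cover $R$. By inclusion--exclusion $\gamma(R)\in H$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pins}}

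We use induction on $m$, the case $m=1$ being trivial. Let $\cl(I)$ be the largest minimizer of $f$ among the supersets of $I$. By submodularity, $\cl$ is a closure operator. Put $\gap(I)=f(N)-f(\cl(I))\ge0$. We need a set of bounded size with gap zero.

Let $Y$ be closed. For $T\supseteq Y$ put $e(T)=f(T)-f(Y)\ge0$. Both $e(T\cup T')$ and $e(T\cap T')$ are at most $e(T)+e(T')$. For $v\notin Y$ put $Y_v=\cl(Y+v)$, so that
\[
e(Y_v)=\gap(Y)-\gap(Y+v)\le\gap(Y).
\]
Say that $u\notin Y$ is \emph{below} $v$ if $u\in Y_v$. This is a preorder, and we call its equivalence classes \emph{classes}. An \emph{ideal} is a union of $Y$ and some of the sets $Y_v$. One $v$ from each maximal class of the ideal suffices. Every closed superset of $Y$ is an ideal.

\medskip\noindent\emph{Step 1: making the gap small.}
Take a minimal ideal with label $\gamma(N)$. As observed in~\cite{NNSZ}, (G1) implies that it has fewer than $m$ maximal classes. By hypothesis its $e$-value is at least $\gap(Y)$. So if $\gap(Y)>0$, some $v$ satisfies $\gap(Y+v)\le(1-1/m)\gap(Y)$.

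Let $n_0=2m^2$, and let $\theta$ be the least gap of a set of at most $2^mn_0$ elements. We may assume $\theta>0$. Start from a set attaining $\theta$ and apply the last paragraph boundedly many times. We obtain the closure $Y$ of a set of bounded size such that
\begin{equation}\label{eq:eta}
(n_0+1)\eta<\theta,\qquad\text{where }\eta=(2n_0^2+m^{n_0}+n_0)\gap(Y).
\end{equation}
We fix this $Y$ from now on.

\medskip\noindent\emph{Step 2: selecting classes.}
Start with $H=0$ and repeat the following while $H\ne G$. Consider the classes that are maximal among those with label outside $H$, and that are not below a class selected earlier. If there are at least $2m^2$ of them, select $2m$ with a common label, and enlarge $H$ to the subgroup generated by $H$ and this label.

If there are fewer, then the closure $Y'$ of $Y$ and boundedly many elements contains every class with label outside $H$. Apply the induction hypothesis to the function $S\mapsto f(Y'\cup\bigcup S)$ on the classes outside $Y'$, whose labels lie in $H$. Closed supersets of $Y'$ are unions of $Y'$ and such classes. So adding one element of each class obtained gives gap zero, and we are done.

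We may thus assume that we reach $H=G$. The selected classes $K_1,\dots,K_n$, where $n\le n_0$, are pairwise incomparable. Divide them into two \emph{teams}, each receiving $m$ classes from each round. For every proper subgroup, each team has at least $m$ classes with label outside it.

\medskip\noindent\emph{Step 3: enlarging the classes.}
Let $Y_i=Y_v$ for $v\in K_i$. Put $Z=\bigcup_iY_i$ and $Z'=\bigcup_{i\ne j}(Y_i\cap Y_j)$. Choose a minimal ideal $J\subseteq Z\setminus\bigcup_iK_i$ such that the sets $R_i=Y_i\setminus(Z'\cup J)$ satisfy $\gamma(R_i)=\gamma(K_i)$ for all $i$. One exists, because $Z\setminus\bigcup_iK_i$ qualifies. By (G1) for the group $G^n$, the ideal $J$ has fewer than $m^n$ maximal classes. The sets $R_i$ are pairwise disjoint, and $Z\setminus R_i=Z'\cup J\cup\bigcup_{j\ne i}Y_j$. Hence $e(Z)\le\eta$ and $e(Z\setminus R_i)\le\eta$.

\medskip\noindent\emph{Step 4: a contradiction.}
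For $X\subseteq R_i$ put $\varphi_i(X)=e((Z\setminus R_i)\cup X)$. For each $i$ and each subgroup $H$ with $\gamma(R_i)\notin H$, take the element given by Lemma~\ref{lem:element}. These form a set $I$ of size at most $2^mn_0$, so $\gap(I)\ge\theta$. Let $T=\cl(I)\cap Z$. Then
\[
f(T)\le f(\cl(I))+f(Z)-f(\cl(I)\cup Z)\le f(N)-\theta+\eta .
\]

Put $d_i=\varphi_i(T\cap R_i)\ge0$. By submodularity, replacing $T\cap R_i$ in $T$ by a subset $X$ raises $f$ by at most $\varphi_i(X)-d_i$. If we do so for several $i$ at once, the increase is at most the sum of these bounds. For $X=\varnothing$ the bound is at most $\eta-d_i$. For a subset $X$ given by Lemma~\ref{lem:element} it is at most $d_i$.

Say that the sum of the $d_i$ over the first team is at most that over the second. Use $X=\varnothing$ throughout the second team. For each $i$ in the first team, use either $\varnothing$ or a subset $X_i$ given by Lemma~\ref{lem:element}. The total increase is at most $n\eta$. By \eqref{eq:eta}, every resulting set has value less than $f(N)$.

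We choose the sets $X_i$ one at a time. Let $\Sigma$ be the set of subset sums of the labels $\gamma(X_i)$ chosen so far. If $\Sigma\ne G$, take the subgroup $H$ from (G2), an unused index $i$ of the first team with $\gamma(R_i)\notin H$, and $X_i$ with $\gamma(X_i)\notin H$. This enlarges $\Sigma$, so $\Sigma=G$ after fewer than $m$ choices. Hence some resulting set has label $\gamma(N)$, contrary to the hypothesis. \qed

\section{Algorithm for the graphic case}\label{sec:graphic}

Suppose $B_s$ is graphic. We identify its vectors with vectors $\one_b-\one_a$, where $a,b$ belong to a vertex set $V$. Each module that is not fixed has an edge or a triangle of the graph as its port. The two or three vertices involved are its \emph{terminals}.

Solve the LP at $s$ without the group constraint, respecting the fixed modules. Translate so that an optimal vertex is $0$, and pass to reduced costs. Then $c_ex_e\ge0$ for every column $e$ and every $x$ within the bounds. The solution $x^*$ has total boundary $0$ and is default on every module. We may assume $x^*\ne0$. Let $K,C$ be as in Theorem~\ref{thm:flowers}. By guessing a power of two, we scale the costs so that $C<c^\intercal x^*\le2C$.

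\subsection{A metric}

Mark modules by Lemma~\ref{lem:marks} at $0$. Define a digraph $D$ on $V$ as follows. For each module, each pair $(a,b)$ of its terminals and each label, add an arc $(a,b)$ for the cheapest step with that label and boundary $\one_b-\one_a$, if there is one. We allow $a=b$. The arc inherits the label and the cost of the step, and its cost is increased by $2$ if the module is marked.

Decompose $x^*$ into steps by Lemma~\ref{lem:pieces}. No loop occurs, as $x^*$ is default. The corresponding arcs form a circulation in $D$, which we decompose into cycles. By (G1) and the optimality of $x^*$, there are fewer than $m$ of them. We call them \emph{the cycles of $x^*$}. The steps within a module share a tail or a head, so each module has fewer than $m$ steps.

\begin{lemma}\label{lem:prices}
We can compute $\rho\in\R^V_{\ge0}$ with $\rho(V)\le K$ such that the following holds. Let the \emph{length} of an arc be its cost plus the $\rho$-value of its tail, and let $\lambda(v,h)$ be the least length of a closed walk through $v$ with label $h$. Then $\sum_{h\in G}\lambda(v,h)\ge1$ for every $v$.
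\end{lemma}

\begin{proof}
Suppose the flowers of cost at most $1$ have a packing of weight $K$. They use no marked module. Theorem~\ref{thm:flowers}, applied to their union, gives disjoint cycles of label $\gamma(x^*)$ and cost at most $C$. These cycles satisfy the hypothesis of Lemma~\ref{lem:marks}. So some solution with the boundary and label of $x^*$ has cost at most $C$, a contradiction.

By LP duality there is $\rho\ge0$ with $\rho(V)\le K$ that gives weight at least $1$ to every flower of cost at most $1$. Closed walks through $v$ with all $m$ labels together form a flower, so $\rho$ is as required. The required inequalities define a polyhedron that can be separated by shortest path computations on $V\times G$. So we can find such a $\rho$ by the ellipsoid method.
\end{proof}

The cycles of $x^*$ have total length at most $\Lambda=2C+mK+2m^3$. Write $\dist$ for distance in $D$, and put $\eta=1/(5m^2)$. A set $U\subseteq V$ is \emph{small} if $\dist(a,b)\le\eta$ for all $a,b\in U$.

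\begin{lemma}\label{lem:small}
If $U$ is small, there are a proper subgroup $H$ and $\theta\in G^U$ such that every arc $(a,b)$ with $a,b\in U$ and length at most $2\eta$ has its label in $\theta(b)-\theta(a)+H$.
\end{lemma}

\begin{proof}
Fix $v\in U$, and let $H$ be generated by the labels of the closed walks through $v$ of length at most $4\eta$. If $H=G$, every element is a sum of at most $m$ generators. Then $\sum_h\lambda(v,h)\le4\eta m^2<1$, which is false. Let $\theta(a)$ be the label of a shortest $v$--$a$ path. The claim follows by comparing the closed walks $v\to a\to b\to v$ and $v\to b\to v$.
\end{proof}

\subsection{The dynamic program}

An \emph{out-ball} is a set $\{w:\dist(v,w)\le r\}$, and an \emph{in-ball} is a set $\{w:\dist(w,v)\le r\}$. Let $q$ be a sufficiently large constant, and let $\mathcal U$ consist of all Boolean combinations of at most $q$ balls. This family has polynomial size.

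A module is \emph{inside} $U$ if at least two of its terminals lie in $U$. A \emph{slot} is a triple $(U,\beta,h)$ with $U\in\mathcal U$, $\beta\in\Z^V$, $\|\beta\|_1\le q$ and $h\in G$. In each slot we keep the cheapest solution found so far on the modules inside $U$ with boundary $\beta$ and label $h$.

Let $x^*[U]$ be the restriction of $x^*$ to the modules inside $U$. A step of $x^*$ \emph{crosses} $U$ if exactly one end of its arc lies in $U$. All the sets used in the analysis will be crossed boundedly many times. For such a set, $x^*[U]$ belongs to a slot. It is the cheapest solution for that slot, since otherwise we could improve $x^*$. We call $U$ \emph{solved} once $x^*[U]$ has been found.

\medskip\noindent\emph{Initialization.}
Let $U\in\mathcal U$ be small, and put $\kappa=(2m+1)^2$. Call a default solution on a module \emph{cheap} if it costs at most $\eta/\kappa$, and its boundary is supported on $U$ and has entries in $[-m,m]$. A module has at most $\kappa$ cheap solutions. The solution $x^*$ is cheap on all but boundedly many modules inside $U$. Guess $x^*$ on these exceptions and on the marked modules.

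On every other module inside $U$, tighten the bounds to the smallest box that contains $0$ and all cheap solutions, and require the boundary to be supported on $U$. The latter amounts to giving the module a private copy of its terminal outside $U$, so the system stays regular by (S2).

Every solution in such a box costs at most $\eta$. By Lemma~\ref{lem:pieces}, it is a sum of steps of cost at most $\eta$ whose arcs can be taken with both ends in $U$. These arcs have length at most $2\eta$, since $\rho\le\eta$ on a small set with at least two vertices. By Lemma~\ref{lem:small}, the solutions with a given total boundary have labels in one coset of a proper subgroup. We can therefore optimize for every slot of $U$ by Lemma~\ref{lem:narrow}. In this way all small sets of $\mathcal U$ that are crossed boundedly many times are solved.

\medskip\noindent\emph{Rounds.}
We then perform $|V|+2$ rounds. In a round, we try every $U\in\mathcal U$ and every list of at most $q$ vectors, each of which is a stored solution or a default solution on one module. On each module inside $U$ we take the first nonzero value offered by the list, or $0$ if there is none. We offer the result to its slot, if it has one. This gives the following rule.

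\begin{itemize}
\item[$(*)$] Suppose the vertices of $U$ on the cycles of $x^*$ are covered by boundedly many solved sets. Then $U$ is solved in the next round.
\end{itemize}

Indeed, a module inside $U$ on which $x^*\ne0$ has a step with an end in $U$, and hence in one of the solved sets. Either the module is inside that set, or the step crosses it. The latter happens boundedly often.

\subsection{Correctness}

We show that $V$ gets solved, so that $x^*$ is found. Put $p=\lceil2\Lambda/\eta\rceil+m$ and $\delta=\eta/(8p)$.

An arc leaves the out-ball of radius $r$ around a given center only for $r$ in an interval no longer than the arc. A cycle enters a set as often as it leaves it. So every interval of radii of length $\delta$ contains one whose ball is crossed at most $2\Lambda/\delta$ times. The same holds for in-balls. We always choose radii in this way.

By deleting arcs, split the cycles of $x^*$ into at most $p$ \emph{coarse} paths of length at most $\eta/2$. Split these further into boundedly many \emph{fine} paths of length at most $\delta$. For each fine path, take an out-ball around its first vertex and an in-ball around its last vertex, with radii in $[\delta,2\delta]$. Both contain the path. These balls partition $V$ into boundedly many atoms. By $(*)$ it suffices to solve each atom $X$ within $|V|+1$ rounds.

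Suppose $X$ meets two fine paths $Q,Q'$ that lie in this order on one coarse path. Then $X$ is contained in the in-ball of $Q$ and in the out-ball of $Q'$. All distances within $X$ are thus at most $2\delta+\eta/2+2\delta\le\eta$. So $X$ is small and is solved at the start.

Otherwise $X$ meets at most $p$ fine paths. We order the vertices of $X$ on these paths as $w_1,w_2,\dots$ so that
\begin{equation}\label{eq:order}
i\le j\ \text{ and }\ \dist(w_j,w_i)\le2\delta\quad\Longrightarrow\quad\dist(w_i,w_j)\le3p\delta .
\end{equation}
To choose $w_i$, take from each fine path its first vertex in $X$ that is not yet listed. Form a digraph on these at most $p$ vertices, with an arc whenever the distance is at most $3\delta$. Pick $w_i$ in a strong component that no arc enters. If $w_j$ is as in \eqref{eq:order}, then the vertex $w$ taken from its fine path satisfies $\dist(w,w_i)\le3\delta$. So $w$ lies in the same component as $w_i$, and $\dist(w_i,w_j)\le3(p-1)\delta+\delta$.

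For each $h$, choose the following at most $p+1$ centers: the vertex $w_h$, and on each fine path its last vertex in $\{w_1,\dots,w_h\}$, if any. Around each center take an in-ball with radius in $[\delta,2\delta]$. Let $U_h$ be the intersection of $X$ with the union of these balls. Then $w_1,\dots,w_h\in U_h$.

Intersect each of these in-balls with an out-ball that has the same center and a radius in $[3p\delta,4p\delta]$. The resulting sets are small, and hence solved. By \eqref{eq:order} they contain every $w_j\in U_h$ with $j\ge h$. The vertices $w_j$ with $j<h$ lie in $U_{h-1}$. By $(*)$ and induction, $U_h$ is solved by round $h$. The last set $U_h$ contains all the $w_j$, so $X$ is solved one round later.

The numbers of balls, crossings and guessed modules in this analysis depend only on $m$. This determines $q$ and completes the proof of Theorem~\ref{thm:group}, given Theorem~\ref{thm:flowers}.

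\section{Disjoint cycles with a prescribed label}\label{sec:flowers}

We first prove a statement without costs. We then find a cheap subgraph to which it applies. Put $h=8^m$.

\subsection{An algebraic lemma}

\begin{lemma}\label{lem:algebra}
Let $D$ be a labelled digraph with vertex sets $S$ and $T$, where $|T|>4h$. Let $u$ be a vertex reachable from every vertex of $T$. Suppose that for every set $Z$ of at most $h$ vertices, $D-Z$ has a strong component $B(Z)$ that is a flower, contains all but at most $2|Z|$ vertices of $T$, and is reachable from $S$ in $D-Z$. Then every $g\in G$ is the label of a vertex-disjoint union of an $S$--$u$ path and cycles.
\end{lemma}

\begin{proof}
Each $B(Z)$ contains more than half of $T$, so $Z\subseteq Z'$ implies $B(Z')\subseteq B(Z)$. Add a loop of label $0$ at every vertex, which does not affect the conclusion.

Take an indeterminate $z_e$ for each arc, and let $\F=\mathbb C(z)$. For a character $\chi$ of $G$, let $A_\chi(a,b)=\sum_{e=(a,b)}\chi(\gamma_e)z_e$. Put $\delta_\chi=\det(I-A_\chi)$ and $R_\chi=(I-A_\chi)^{-1}$. For $|X|=|Y|$, Jacobi's identity expresses $\delta_\chi\det R_\chi(X,Y)$ as a sum over the vertex-disjoint unions of $|X|$ paths from $X$ to $Y$ and cycles. Each contributes its own monomial, multiplied by $\chi$ of its label and by a sign independent of $\chi$. With Menger's theorem this gives the classical representation of gammoids~\cite{Mas}:
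\begin{equation}\label{eq:rank}
\rank R_\chi(X,Y)=\min\{|Z|:Z\text{ meets every $X$--$Y$ path}\}\qquad\text{for all }X,Y.
\end{equation}

A \emph{relation} is a family of vectors $c_\chi\in\F^{V(D)}$ such that the vectors $f_\chi=R_\chi c_\chi$ sum to zero on $S$. Fix a character $\chi_1$. A relation is \emph{$s$-good} if all $c_\chi$ are supported on a set $U$ with $|U|\le s$, and $f_{\chi_1}$ has no zero on $B(Z)$ for some $Z$ with $|Z|\le s$.

Suppose the lemma fails for $g$. By orthogonality of characters, $c_\chi=\overline{\chi(g)}\,\delta_\chi\one_u$ is a relation. It is $1$-good, because $B(\varnothing)$ reaches $u$. We eliminate the other characters one by one.

\medskip\noindent\emph{Claim.} Let $8s\le h$ and $\chi_0\ne\chi_1$. From an $s$-good relation we can obtain an $8s$-good relation with $c_{\chi_0}=0$, in which the components that were zero remain zero.

\medskip
Differentiating the relation with respect to $z_e$, for an arc $e=(a,b)$, gives the relation
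\begin{equation}\label{eq:derivative}
\partial_ec_\chi+\chi(\gamma_e)f_\chi(b)\,\one_a .
\end{equation}
Call a vertex $a\notin U$ \emph{useful} if some $\F$-linear combination of the relations \eqref{eq:derivative}, over the arcs leaving $a$, has entry $1$ at $a$ for $\chi_1$ and entry $0$ at $a$ for $\chi_0$.

Let $|Z'|\le6s$. We show that $B=B(Z\cup Z'\cup U)$ contains a useful vertex. If not, then for each $a\in B$ there is $\theta(a)\in\F$ with
\[
\chi_1(\gamma_e)f_{\chi_1}(b)=\theta(a)\chi_0(\gamma_e)f_{\chi_0}(b)\qquad\text{for all arcs }e=(a,b).
\]
The added loop gives $\theta(a)f_{\chi_0}(a)=f_{\chi_1}(a)\ne0$. For the arcs within $B$ it follows that $\chi_1(\gamma_e)/\chi_0(\gamma_e)=\theta(a)/\theta(b)$. So $\chi_0$ and $\chi_1$ agree on the labels of all cycles of $B$. This is impossible, as $B$ is a flower.

Thus no $6s$ vertices separate $T$ from the useful vertices. By Menger's theorem, there are $t=6s+1$ disjoint paths from $T$ to useful vertices $a_1,\dots,a_t$. Put $U'=U\cup\{a_1,\dots,a_t\}$, so $|U'|\le8s$. Take a relation witnessing the usefulness of each $a_i$, and consider their linear combinations. Requiring the $\chi_0$-component to vanish imposes at most $s$ linear conditions. The $\chi_1$-components of the remaining combinations form a subspace $\mathcal W\subseteq\F^{U'}$ of dimension at least $t-s$. Its codimension is at most $2s$.

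Let $N$ be the set of vertices at which $R_{\chi_1}c$ vanishes for all $c\in\mathcal W$. Then $R_{\chi_1}(N,U')$ has rank at most $2s$. By \eqref{eq:rank}, a set $Z''$ of at most $2s$ vertices separates $N$ from $U'$. Of our $t$ paths, at most $2s$ meet $Z''$ and at most $4s$ start outside $B(Z'')$. So $B(Z'')$ reaches $U'$ in $D-Z''$, and is therefore disjoint from $N$. As $\F$ is infinite, there is $c\in\mathcal W$ such that $R_{\chi_1}c$ has no zero on $B(Z'')$. This proves the claim.

\medskip
After $m-1$ applications we have an $s$-good relation, with $s=8^{m-1}$, that involves only $\chi_1$. The zero set $N$ of $f_{\chi_1}$ then contains $S$. Let $Z'$ be a smallest set separating $N$ from $U$, so that $|Z'|\le s$. Pick $a\in B(Z\cup Z')$. Since $S$ reaches $a$ in $D-Z'$, the set $Z'$ also separates $N+a$ from $U$. By \eqref{eq:rank}, the row $R_{\chi_1}(a,U)$ is a combination of the rows of $R_{\chi_1}(N,U)$. Hence $f_{\chi_1}(a)=0$, although $a\in B(Z)$. This contradiction proves the lemma.
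\end{proof}

\subsection{Proof of Theorem~\ref{thm:flowers}}

Each flower contains a flower whose vertices are covered by at most $3m$ paths. To see this, keep at most $m$ cycles whose labels generate $G$, and join each to a root in both directions. We may assume that all flowers in the packing are of this kind.

Put $n=4h+1$ and $K_0=1$, and define
\[
\omega_i=\max\{2K_i,\,8(mh+1)\},\qquad K_{i+1}=K_i+3m(n+2)(\omega_i+1),\qquad K=K_m.
\]
Suppose we have a packing of weight at least $K_{i+1}$. If one of its flowers is disjoint from flowers of total weight at least $K_i$, set it aside and continue with those flowers. If this succeeds $m$ times, we have $m$ disjoint flowers. By (G2), choosing at most one cycle from each produces every label, at cost at most $m$.

Otherwise we reach a packing of weight at least $K_{i+1}$ in which every flower misses less than $K_i$ of the weight. Put $\omega=\omega_i$. Some path $P$ within a flower meets flowers of total weight at least $(n+2)(\omega+1)$. Add differences of a potential in $G$ to the labels so that all arcs of $P$ have label $0$. This does not change the labels of cycles.

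Let $Q$ be the shortest final segment of $P$ that meets flowers of total weight at least $\omega$, and let $\mathcal F_0$ be the family of these flowers. Assign every other flower meeting $P$ to the first vertex of $P$ that it contains. Each vertex carries weight at most $1$. So $P-Q$ has consecutive segments $I_1,\dots,I_{n+1}$ whose assigned families $\mathcal F_1,\dots,\mathcal F_{n+1}$, like $\mathcal F_0$, each have weight in $[\omega,\omega+1]$.

\medskip\noindent\emph{Cheap linkages.}
Consider two of these families, possibly equal. Give each intersecting pair $(F,F')$, with one flower from each, the product of the two weights divided by $2(\omega+1)$. The pairs have total weight at least $\omega/8\ge mh+1$. Those whose union contains a given vertex have total weight at most $1$.

The \emph{cover} of the digraph has the vertices $(v,g)$ with $g\in G$, and an arc from $(a,g)$ to $(b,g+\gamma_e)$ for each arc $e=(a,b)$. Let $j,j'\ge1$ and $g\in G$. For an intersecting pair from $\mathcal F_j\times\mathcal F_{j'}$, the cover of $F\cup F'$ contains a path from $I_j\times\{0\}$ to $I_{j'}\times\{g\}$ of cost at most $2m$. These paths form a fractional flow of value at least $mh+1$ that respects unit vertex capacities. By integrality of minimum-cost flows, there are $mh+1$ disjoint such paths that avoid $Q\times G$ and have total cost at most $2m(mh+1)$.

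In the same way, the pairs from $\mathcal F_0\times\mathcal F_j$ yield $h+1$ disjoint $Q$--$I_j$ paths in the digraph itself. They have total cost at most $2(h+1)$ and meet $Q$ only in their first vertices.

Let $D'$ be the union of $P-Q$, the latter paths, and the projections of the former, over all $j,j',g$. Its cost is bounded in terms of $m$. The vertices of $S=V(D')\cap V(Q)$ have no entering arc in $D'$.

\medskip\noindent\emph{Applying Lemma~\ref{lem:algebra}.}
Let $t_j$ be the last vertex of $I_j$, let $T=\{t_1,\dots,t_n\}$, and let $u$ be the last vertex of $P-Q$. Given $Z$ with $|Z|\le h$, call $t_j$ \emph{intact} if $I_j$ and $I_{j+1}$ avoid $Z$. All but at most $2|Z|$ vertices of $T$ are intact.

Let $t_j$ and $t_{j'}$ be intact and $g\in G$. One of the paths from $I_{j+1}\times\{0\}$ to $I_{j'}\times\{g\}$ avoids $Z\times G$. So $D'-Z$ has a walk of label $g$ from $t_j$ to $t_{j'}$. The intact vertices therefore lie in one strong component, and this component is a flower. It is reachable from $S$, since one of the $Q$--$I_j$ paths avoids $Z$.

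For each $g$, Lemma~\ref{lem:algebra} now gives a disjoint union in $D'$ of cycles and a path from some $v\in S$ to $u$, with total label $g$. It contains no vertex of $Q$ other than $v$. Closing the path along $P$ from $u$ to $v$ gives disjoint cycles of label $g$ and bounded cost. \qed

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:main} settles the $\Delta$-modular conjecture for nearly TU matrices. The exponent of the running time depends on $k$ and $\Delta$, and we have not tried to optimize it.

The conjecture itself remains open. So does a natural intermediate case, suggested by the connection with matroid minors discussed in~\cite{AFJ}: that of $\Delta$-modular matrices which differ from a TU matrix by a matrix of bounded rank. Our proof does not cover it, because the extra equations need no longer be bounded on circuits. An example is given by circulations on a torus in a prescribed homology class. The system is unimodular, yet single cycles can have arbitrarily large classes. We do not know whether Proposition~\ref{prop:section} holds when one only assumes that $\left[\begin{smallmatrix}A\\W\end{smallmatrix}\right]$ has full row rank and bounded maximal minors.

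\end{document}
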